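\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{thmA}{Theorem A (galloping)}
\newtheorem*{thmB}{Theorem B (chaos)}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\cT}{\mathcal T}
\newcommand{\cE}{\mathcal E}
\newcommand{\cD}{\mathcal D}
\newcommand{\ff}{\mathfrak f}
\newcommand{\fr}{\mathfrak r}
\newcommand{\tU}{\tilde U}
\newcommand{\bU}{\bar U}

\title[Stable shocks, unstable Riemann problems]{Stable shocks, unstable Riemann problems:\\ galloping, chaos, and failure of the inviscid limit in gas dynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For the one-dimensional Navier--Stokes--Fourier equations with a strictly convex equation of state, we ask whether stability of the individual shocks guarantees (i) that the Riemann solution describes the flow for large time, (ii) that the inviscid limit exists, and (iii) that the total variation stays bounded. All three answers are negative. We construct a gas and an open set of Riemann problems, each with a unique solution whose two shocks are viscously stable, such that an open set of viscous flows approach Euler flows that are periodic in $\log t$ and not self-similar. For other data the shock speeds are chaotic and the total variation grows like a power of $t$. The gas satisfies the conditions of Bethe, Weyl and Smith, except that its convex isentropes are straight on one arbitrarily short pressure interval. The proof reduces the viscous dynamics to the iteration of an interval map, and includes an analytical proof of viscous stability up to the inviscid stability boundary.
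\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In Lagrangian coordinates, a viscous heat-conducting gas obeys
\begin{equation}\label{NS}
\tau_t-v_x=0,\qquad v_t+p_x=\Big(\frac{\mu v_x}{\tau}\Big)_x,\qquad
\Big(e+\frac{v^2}2\Big)_t+(pv)_x=\Big(\frac{\mu vv_x+\kappa T_x}{\tau}\Big)_x .
\end{equation}
Here $\mu,\kappa>0$ are constants, $e=\bar e(\tau,S)$ is the equation of state, $p=-\bar e_\tau$ and $T=\bar e_S$. We write $U=(\tau,v,T)$. A guiding principle of shock theory is that a solution with limits $U_l,U_r$ at $x=\mp\infty$ approaches, as $t\to\infty$, the solution of the Riemann problem $(U_l,U_r)$ for the Euler equations. The function
\begin{equation}\label{Unu}
U^\nu(x,t)=U(x/\nu,t/\nu)
\end{equation}
solves \eqref{NS} with coefficients $\nu\mu,\nu\kappa$, so this is also the simplest case of the inviscid limit.

For weak waves in an ideal gas the principle is a theorem: see \cite{HM} for two shocks and \cite{KVW} for generic patterns, and compare the small-variation theory of \cite{BB}. A single large shock is nonlinearly stable if its profile satisfies a spectral condition \cite{MaZ1,MaZ2}. That condition has recently been verified for strong shocks in common ideal gases \cite{Hu}.

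For general gases with the structure of Bethe and Weyl \cite{Be,W}, Riemann solutions may be nonunique \cite{Sm}, and Menikoff and Plohr \cite{MP} asked whether stability of the shocks identifies the physical one. Barker, Freist\"uhler and Zumbrun \cite{BFZ} proved that convexity of $\bar e$ allows inviscidly unstable shocks. They also looked for ``galloping'', that is, sustained oscillation of the shock speed \cite{TZ}. Numerically they found a Hopf bifurcation in an artificial system (see \cite{BT} for later work on unstable profiles), but none in gas dynamics, where viscous and inviscid stability always agreed. This suggests that a convex gas can misbehave only through an unstable shock or a nonunique Riemann solution. \emph{If the Riemann solution is unique and its shocks are viscously stable, is it the limit of the viscous flow? Does the inviscid limit at least exist? Can a gas gallop although none of its shocks is unstable?}

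We consider smooth equations of state on $\tau>0$, $S\in\R$ with the following properties.
\begin{itemize}
\item[(E1)] The Hessian of $\bar e$ is positive definite.
\item[(E2)] $e$, $p$, $T$ and $p_S$ are positive.
\item[(E3)] For fixed $\tau$, $e$ and $p$ tend to $0$ as $S\to-\infty$ and to $\infty$ as $S\to+\infty$. Also $e\to0$ as $\tau\to\infty$ with $S$ fixed, and as $\tau\to0$ with $p$ fixed.
\item[(E4)] $p_{\tau\tau}\ge0$ at fixed $S$, with equality only for $p$ in one short interval.
\end{itemize}
Apart from the exceptional interval, which may be as short as we like, these are the hypotheses of \cite{Sm} together with thermodynamic stability.

A \emph{Riemann solution} is a self-similar solution made of a $1$-wave, a contact and a $3$-wave, each acoustic wave being an entropy-admissible compressive shock or a centered rarefaction. The profile of a Lax shock is \emph{stable} if it satisfies the Evans condition of \cite{MaZ1}: it is a transversal connection, the Lopatinski determinant is nonzero, and the linearized operator has no eigenvalue $\lambda\neq0$ with $\Re\lambda\ge0$. Open sets of initial data refer to the norm $\|\cosh(\theta x)\,\cdot\|_{H^{20}}$ on differences, with $\theta>0$ small. Our main results are the following.

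\begin{thmA}
Let $\mu>0$. There is an equation of state satisfying {\rm(E1)--(E4)} such that, for every sufficiently small $\kappa>0$, the following holds for a nonempty open set of pairs $(U_l,U_r)$.

{\rm(i)} There is exactly one Riemann solution. Its acoustic waves are two Lax shocks with stable profiles.

{\rm(ii)} There are $\Lambda>1$ and an open set of initial data, some of which equal the Riemann data outside a bounded interval, for which the solution of \eqref{NS} is global, stays in a compact set of states, and satisfies
\[
U(\Lambda^nx,\Lambda^nt)\to U_\infty(x,t)\quad\text{in }L^1_{\rm loc}\text{ as }n\to\infty .
\]
The limit $U_\infty$ is an entropy solution of the Euler equations with Riemann data $(U_l,U_r)$. It is invariant under dilation by $\Lambda$, but it is not self-similar.

{\rm(iii)} For these data $U^\nu$ has no limit as $\nu\to0$, even in distributions. Its limit points are the dilates of $U_\infty$, and the Riemann solution is not among them.
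\end{thmA}

\begin{thmB}
For the same gas and the same $\mu,\kappa$ there is another nonempty open set of pairs $(U_l,U_r)$, each with an open set of initial data of the same kind, for which the solution is global, stays in a compact set of states, and satisfies
\[
\operatorname{TV}U(\cdot,t)\ge c\,t^{\vartheta}\qquad\text{for some }c,\vartheta>0 .
\]
Moreover, there are disjoint compact intervals $J_\pm$ such that, for each of these solutions and every sequence of signs $(\epsilon_n)$, there are times $t_n$ with $1<c'\le t_{n+1}/t_n\le C$ at which the speed of the left shock layer lies in $J_{\epsilon_n}$.
\end{thmB}

In both theorems each of the two shock layers is close, at every instant, to a stable profile. No spectral assumption and no numerical computation is used.

\subsection{Inviscid analysis}
Let a shock have downstream Mach number $s$, and put $\Gamma=[p]\,p_S/(T|p_\tau|)$, evaluated downstream. The signed Lopatinski condition of \cite{BFZ} is $\Gamma<1+s$, while their condition for monotonicity of the Hugoniot curve is $\Gamma<1+s^2$. In the gap between the two, the shock amplifies sound that reaches it from behind, as observed by Fowles and Swan \cite{FS}. The reflection coefficient tends to infinity at the Lopatinski boundary.

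We place such a shock back to back with a second one whose reflection coefficient is negative. A sound signal is changed in each round trip by a map $F$, a composition of the two Hugoniot curves. Riemann solutions are the fixed points of $F$. In Part I we construct a gas for which $F$ has an attracting $2$-cycle, or a horseshoe, according to the data.

Products of reflection coefficients are familiar from the inviscid stability conditions of \cite{Sc,BC,Le}; for a polytropic $p$-system the same bouncing pattern gives no unbounded growth \cite[\S6.2]{BCZ}. The reduction of a linear wave equation with nonlinear boundary conditions to an interval map is also classical \cite{SMR}. The new point is that this mechanism occurs in \eqref{NS} and survives viscosity and heat conduction for all time.

\subsection{Viscous analysis}
Part II has two main steps. Theorem \ref{t:spec} shows that our profiles are stable whenever $\Gamma<1+s$, and lose stability at $\Gamma=1+s$ through a simple real eigenvalue. This is the behavior found numerically, for other gases, in \cite{BFZ}. Theorem \ref{t:map}, the technical core of the paper, shows that the viscous flow follows $F$ with an error $O(t^{-1/24})$ per round trip.

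Since $F$ amplifies errors, we do not compare $U$ with a fixed approximate solution. We show instead that $U$ remains slowly varying. A round trip steepens a signal by the factor $|F'|$, but the Doppler shifts at the receding shocks stretch it by a much larger factor. A weighted energy estimate for $U_t$ expresses this gain. Its boundary terms are identified by a Liouville theorem for the linearized shock layer.

\subsection{Discussion and open problems}
Theorem A shows that no selection rule among Riemann solutions, whether based on shock stability or on anything else, can describe the inviscid limit for all convex gases. The galloping found here has a period proportional to $t$. It is not a Hopf bifurcation of one profile, and we do not address question (iv) of \cite{BFZ}.

Three restrictions should be stated. The conductivity is small, though fixed and positive. The data contain two well-separated layers, so $U^\nu(\cdot,0)$ is a smoothing of the Riemann data on a scale $C\nu$ with $C$ large. Finally, genuine nonlinearity fails on a short pressure interval. Without this degeneracy the trapped sound could form secondary shocks. By continuous dependence, any given finite number of oscillations survives a small perturbation making $p_{\tau\tau}>0$, but we do not know whether all of them do.

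\bigskip
\centerline{\bf PART I. THE INVISCID RETURN MAP}
\medskip

Section \ref{s:gas} constructs a gas that is nearly barotropic in the relevant region, except in a thin range of entropies. Section \ref{s:map} computes its return maps.

\section{The equation of state}\label{s:gas}

Put
\[
j_1^*=\tfrac32,\quad s_1^*=\tfrac12,\qquad j_3^*=10^{-10},\quad s_3^*=1-j_3^*,\qquad \mathcal J=[j_3^*/2,\,8/5],
\]
and let $\mathcal B=[2-d,2+d]$ with any $0<d<j_3^*/4$. Choose smooth functions as follows.
\begin{itemize}
\item $r(p)>0$ has $r'<0$ on $(0,\infty)$, $r'=-1$ on $\mathcal B$ and $r''>0$ off $\mathcal B$. It is a multiple of $p^{-1/2}$ near $0$ and near $\infty$, and
\[
r(2)=1,\qquad r(2-j_i^*)=1+j_i^*/(s_i^*)^2\quad(i=1,3),\qquad r'(2-j_3^*)=-2 .
\]
This is possible because $1<(s_3^*)^{-2}<2<(s_1^*)^{-2}$. Set $h_0(p)=\int_0^pr$ and $\zeta_*=2+r(2/5)$.
\item $\phi(p)$ has $\phi'>0$, equals $p-\frac32$ near $\mathcal B$, and is a multiple of $p^{1/2}$ near $0$ and near $\infty$.
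\item $g_0(p)$ has $g_0(0)=0$, $g_0''\le0\le g_0'''$, and $g_0=1$ for $p\ge\frac14$.
\item $f_0(\zeta)$ is nondecreasing, equals $\zeta$ on $[0,\frac12]$ and $1$ on $[1,\zeta^\sharp]$, and has slope $1$ near $\infty$. The large constant $\zeta^\sharp$ is fixed in the proof of Proposition \ref{p:two}.
\item $\chi\ge0$ is even, supported in $[-1,1]$ and nondecreasing on $[-1,0]$, with $\chi(0)=2$ and $\chi''(0)<0$.
\end{itemize}
For small $\eta>0$ and $p,\zeta>0$ define the enthalpy
\begin{equation}\label{eos}
\begin{gathered}
h(p,\zeta)=f_0(\zeta)h_0(p)+\zeta g_0(p)+b(\zeta)\phi(p),\\
b(0)=0,\qquad b'(\zeta)=\eta e^{-\zeta}+\Big(1+\frac8{27}(\zeta-\zeta_*)\Big)\chi\Big(\frac{\zeta-\zeta_*}\eta\Big).
\end{gathered}
\end{equation}

\begin{lemma}\label{l:eos}
For small $\eta$ there is an increasing diffeomorphism $S\mapsto\zeta$ of $\R$ onto $(0,\infty)$ such that $\tau=h_p$, $e=h-ph_p$ defines an equation of state satisfying {\rm(E1)--(E4)}, with exceptional interval $\mathcal B$.
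\end{lemma}

\begin{proof}
We have $0<b\le C\eta\min(1,\zeta)\le C\eta f_0$, $|\phi''|\le C|r'|$ and $|\phi'''|\le Cr''$. Hence $h_{pp}<0$ and $h_{ppp}\ge f_0r''/2$, and $h_{ppp}=0$ on $\mathcal B$. Also $h_p$ decreases from $\infty$ to $0$, so $(\tau,\zeta)$ are global coordinates, and (E4) holds. Concavity and $h(0,\zeta)=0$ give $e>0$. The inequalities $h_\zeta>0$ and $h_{p\zeta}>0$ give the rest of (E2).

Write $d\zeta/dS=\mathsf t(\zeta)$. Given $h_{pp}<0$, (E1) is equivalent to $h_{SS}>0$, that is, to $\mathsf t'/\mathsf t>-h_{\zeta\zeta}/h_\zeta$. Since $h_0\asymp\phi$ and $b'>0$, the right side is locally bounded in $\zeta$, uniformly in $p$. It is less than $1/\zeta$ for small and for large $\zeta$. So we may take $\mathsf t$ proportional to $\zeta$ near each end, and then $S$ ranges over $\R$.

For fixed $p$, $h_p$ increases from $0$ to $\infty$ with $\zeta$. So for fixed $\tau$, $p\to0$ as $\zeta\to0$ and $p\to\infty$ as $\zeta\to\infty$. Now (E3) follows from $e\le h$, and from $e\ge\zeta-C$ for $p\ge\frac14$.
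\end{proof}

Put $\gamma=h_\zeta$, $\beta=h_{p\zeta}/h_\zeta$ and $\mathsf c^2=-1/h_{pp}$. Then $T\,dS=\gamma\,d\zeta$ and $d\tau=-\mathsf c^{-2}dp+\beta\gamma\,d\zeta$. In the \emph{window} $p\in\mathcal B$, $1\le\zeta\le\zeta^\sharp$,
\begin{equation}\label{window}
\tau=3-p+b(\zeta),\qquad \mathsf c=1,\qquad \gamma=1+(p-\tfrac32)b',\qquad\beta=b'/\gamma .
\end{equation}
There the Euler equations are linear in the variables
\begin{equation}\label{linear}
u=(u_-,u_0,u_+)=(p-2-v,\ \zeta-\zeta_*,\ p-2+v):\qquad u_t+\Sigma u_x=0,\quad \Sigma=\operatorname{diag}(-1,0,1).
\end{equation}
Let $U_*$ be the state $u=0$. At $U_*$, up to errors $O(\eta)$, we have $\beta=1$, $\gamma=2$ and $b''=16/27$, while $b'''=\chi''(0)\eta^{-2}+O(1)$. We call the case $b=0$ \emph{barotropic}; in it $\tau=r(p)$ for $p\ge\frac14$, $1\le\zeta\le\zeta^\sharp$.

\section{Hugoniot curves and the return map}\label{s:map}

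\subsection{Reflection at a shock}
Consider a shock with downstream state in the window and speed $\sigma=\mp s$, $0<s<1$. Let $j>0$ and $\Delta>0$ be the sizes of the jumps in $p$ and $\tau$. Then $\Gamma=\beta j$, with $\beta$ evaluated downstream. Put $(u_{\rm in},u_{\rm out})=(u_-,u_+)$ for a $1$-shock and $(u_+,u_-)$ for a $3$-shock.

\begin{lemma}\label{l:hug}
For fixed upstream state, the downstream states form a curve with regular parameter $s$, along which
\begin{gather}
\gamma\frac{d\zeta}{ds}=s\Delta^2,\qquad \frac{du_{\rm in}}{ds}=\Delta\frac{1+s-\Gamma}{1-s},\qquad
\frac{du_{\rm out}}{ds}=\Delta\frac{\Gamma-1+s}{1+s},\label{hug}\\
\frac{d\Gamma}{ds}=\frac{\Gamma(1-\Gamma)(2-\Gamma)}{s(1-s^2)}+\frac{js\Delta^2b''}{\gamma^3}.\label{dGamma}
\end{gather}
\end{lemma}

\begin{proof}
The jump conditions say that $j=s^2\Delta$, that $v$ drops by $s\Delta$, and that $[h]=j(\tau+\Delta/2)$. The last relation determines $p$ as a function of $\zeta$, since the $p$-derivative of the difference of its sides is $(j-\Delta)/2\ne0$. Differentiating it gives $\gamma\,d\zeta=(\Delta\,dp-j\,d\Delta)/2=s\Delta^2ds$. Combining this with $d\Delta=dp-\beta\gamma\,d\zeta$ gives $s(1-s^2)\,d\Delta=\Delta(2s^2-\Gamma)\,ds$. Up to constants, $u_{\rm in}=(s^2+s)\Delta$ and $u_{\rm out}=(s^2-s)\Delta$, which yields \eqref{hug}. Finally, \eqref{dGamma} follows from $dp/ds=s\Delta(2-\Gamma)/(1-s^2)$ and $d\beta=-\beta^2dp+b''\gamma^{-2}d\zeta$.
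\end{proof}

\begin{definition}\label{d:trap}
A pair $(U_l,U_r)$ is \emph{trapping of size $\delta$} on a compact interval $W$ if the following holds. For $w\in W$ there are a $1$-shock with left state $U_l$ and a $3$-shock with right state $U_r$, smooth in $w$. Their downstream states $U_i^+(w)$ lie in the window and satisfy $|u|_\infty<\delta$, $u_+=w$ and $u_-=H_i(w)$, where:
\begin{itemize}
\item[(T1)] $s_i'(w)>0$, $|s_1-\frac12|<\frac1{10}$, $j_3^*/2<1-s_3<2j_3^*$, and $j_i\in\operatorname{int}\mathcal J$;
\item[(T2)] $H_1'>0$ and $\max|H_3'|<5\min H_1'$;
\item[(T3)] $H_3(W)\subset\operatorname{int}H_1(W)$.
\end{itemize}
The \emph{return map} and the \emph{Doppler exponent} are
\[
F=H_1^{-1}\circ H_3:W\to\operatorname{int}W,\qquad \Theta(w)=\log\rho(s_1(w))+\log\rho(s_3(w)),\quad \rho(s)=\frac{1+s}{1-s}.
\]
\end{definition}

These conditions are open in $(U_l,U_r)$. By \eqref{hug} they imply $\Gamma<1+s$ for all the shocks involved.

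\subsection{The quadratic family}
Shocks with downstream state $U_*$ are parametrized by $j\in\mathcal J$. Up to errors $O(\eta)$ in $C^1$, they have $\Gamma=j$ and $s^2=j/(r(2-j)-1)$. They are Lax shocks, and upstream $2\le\zeta\le\zeta_*-c$. At $\eta=0$ the function $1+s-\Gamma$ has a simple zero at $j_1^*$, since $ds/dj\le0$. The function $\Gamma-1+s$ has a simple zero at $j_3^*$, since there $ds/dj=s(1-2s^2)/(2j)\ne-1$.

So, given small $\eps>0$ and $K\in[-2,0]$, we can choose $U_l,U_r$ with $j_i=j_i^*+O(\eps+\eta)$ such that both Hugoniot curves pass through $U_*$, with $s_i'>0$ and
\begin{equation}\label{taylor}
H_1(w)=\eps w+a_1w^2+c_1w^3+\cdots,\qquad H_3(w)=K\eps w+a_3w^2+c_3w^3+\cdots .
\end{equation}
Up to $O(\eps+\eta)$, formula \eqref{dGamma} gives $d\Gamma/ds=-1+\frac{27}8b''=1$ for the $1$-shock, and $d\Gamma/ds\ge1$ for the $3$-shock. Moreover
\[
6c_i=\frac{\partial H_i'}{\partial\Gamma}\,\frac{j}{\gamma^2}\Big(\frac{d\zeta}{dw}\Big)^2b'''+O(1).
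\]
By \eqref{hug}, the coefficient of $b'''$ is less than $-5$ for $i=1$, and has modulus less than $10^{-10}$ for $i=3$. Hence, with $a_*,c>0$ independent of $\eps$ and $\eta$,
\begin{equation}\label{coef}
a_1=O(\eps+\eta),\qquad a_3=a_*+O(\eps+\eta),\qquad c_1+c_3\ge c\eta^{-2}.
\end{equation}

\begin{proposition}\label{p:two}
For small $\eta$ and every $\delta>0$ there is a nonempty open set of trapping pairs of size $\delta$ with the following properties. The map $F$ has a hyperbolic repelling fixed point $w_0$. All other orbits tend to a hyperbolic attracting $2$-cycle $\{w_a,w_b\}$, and
\begin{equation}\label{doppler}
\Theta(w_a)+\Theta(w_b)>2\Theta(w_0).
\end{equation}
The Riemann solution with middle states $U_1^+(w_0)$, $U_3^+(w_0)$ is the only one.
\end{proposition}

\begin{proof}
Fix a small $\eps$, and then take $\eta$ small. At $K=-1$ we have $F=-w+F_2w^2+F_3w^3+\cdots$ with
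\[
F_2=(a_3-a_1)/\eps,\qquad F_3=(c_1+c_3+2a_1F_2)/\eps>0 .
\]
Thus $F\circ F=w-2(F_3+F_2^2)w^3+\cdots$, and arbitrarily small intervals $W$ around $0$ are mapped into their interiors. For $K$ slightly less than $-1$, a supercritical period doubling gives the stated dynamics on such an interval, with $w_0=0$. If $2\varrho=|w_a-w_b|$, then $w_a+w_b=F_2\varrho^2+o(\varrho^2)$. The difference of the two sides of \eqref{doppler} is therefore $(\Theta'(0)F_2+\Theta''(0))\varrho^2+o(\varrho^2)$. By Lemma \ref{l:hug}, $\Theta'(0)\ge c$ and $|\Theta''(0)|\le C$ uniformly in $\eps,\eta$. Since $F_2\ge c/\eps$, \eqref{doppler} follows.

Now consider any Riemann solution, with middle pressure $p$. Since $0<v_l-v_r<4$, we have $p>\min(p_l,p_r)>\frac14$. If $p>2$, both waves are shocks, and each has $16>[v]^2=2j[e]/(2p-j)$. As $e\ge c\sqrt p-C$ for $\zeta\ge1$, this bounds $p$. Then $[\zeta]\le[h]\le Cj$ bounds $\zeta$. These bounds do not depend on $\zeta^\sharp$, and we fix $\zeta^\sharp$ above them.

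Consequently, as $\eta\to0$, the velocity drop across each wave converges uniformly to the corresponding drop for the $p$-system $\tau=r(p)$. The latter is strictly increasing in $p$. So both middle states tend to $U_*$. They lie on the arcs $|\zeta-\zeta_*|\le\zeta_1$ of the two Hugoniot curves, where $\zeta_1>0$ is small in terms of $\eps$ but independent of $\eta$.

On these arcs $(j,s)$ varies by $O(\zeta_1+\eta)$, and $\beta\le1+O(\zeta_1+\eta)$ because $\chi\le2$. Hence $0<\Gamma<1+s$ on the whole $1$-arc and $0<\Gamma<1-s$ on the whole $3$-arc. By \eqref{hug}, both arcs project to graphs over $u_-$, with $du_+/du_->-1$ on the first and $du_+/du_-<-1$ on the second. The projections meet only once, which proves uniqueness. All of these arguments persist under small changes of $(U_l,U_r)$.
\end{proof}

\begin{proposition}\label{p:horse}
For small $\eta$ and every $\delta>0$ there is a nonempty open set of trapping pairs of size $\delta$ such that, in an affine coordinate $z$ in which $W=[-1.9,1.9]$,
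\[
F\circ F(\pm0.1)>1.35,\qquad F\circ F(\pm1.3)<-1.35 .
\]
\end{proposition}

\begin{proof}
Take $K=1-\sqrt{8.2}$ and $z=a_3w/\eps+K/2$, and let $\eps\to0$ with $\eta$ fixed. By \eqref{taylor} and \eqref{coef}, $H_1'/\eps\to1+O(\eta)$ and $H_3'/\eps\to2z$ on $W$, and $F$ tends to a map within $O(\eta)$ of $z\mapsto z^2-1.8$. The latter maps $W$ into $[-1.8,1.81]$. Its second iterate equals $1.4041$ at $\pm0.1$ and $-1.7879$ at $\pm1.3$.
\end{proof}

\bigskip
\centerline{\bf PART II. VISCOUS DYNAMICS}
\medskip

Section \ref{s:spec} proves stability of the individual profiles. Section \ref{s:nl} shows that the flow between two stable layers follows the return map, and Section \ref{s:end} deduces Theorems A and B. By the symmetry $(x,v)\to(-x,-v)$, statements about one shock need only be proved for a $1$-shock.

\section{Stability of the profiles}\label{s:spec}

\begin{theorem}\label{t:spec}
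Fix $\mu>0$. For small $\eta$ there are $\kappa_0,\delta_0>0$ such that the following holds for $0<\kappa<\kappa_0$. Every shock with $j\in\mathcal J$ and downstream state in $|u|_\infty\le\delta_0$ has a profile $\bU$, smooth in the parameters, with $\bar\tau'\neq0$. For a $1$-shock it joins a repeller to a saddle. The profile is stable if $\Gamma<1+s$. If $\Gamma-1-s$ is positive and small, it has exactly one unstable eigenvalue, which is real and simple.
\end{theorem}

We first treat $\kappa=0$. The entropy then affects the pressure appreciably only in the far tail of the profile, so the feedback on the shock has a long delay, as in square-wave models of detonation \cite{Fi}. Viscosity damps this feedback at all frequencies except zero. Until \S\ref{s:kappa}, the downstream state is $U_*$ and constants are independent of $\eta$.

\subsection{The profile and the Evans function}
In the variable $y=x+st$, a profile satisfies $v'=s\tau'$ and
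\begin{equation}\label{prof}
\frac{\mu s\tau'}\tau=p-\pi,\qquad \frac{\kappa T'}\tau=s\Big(e-e_++\int_{\tau_+}^\tau\pi\Big),\qquad \pi(\tau)=p_+-s^2(\tau-\tau_+),
\end{equation}
where $+$ marks the downstream state. For $\kappa=0$ the second equation defines a curve, on which $\gamma\,d\zeta=(p-\pi)\,d\tau$. In the barotropic case $p-\pi$ is negative between two simple zeros, and $\zeta_*-\zeta\asymp(\tau-\tau_+)^2$.

Since $b=O(\eta)$, the actual curve meets the strip $|\zeta-\zeta_*|\le\eta$ only where $\tau-\tau_+=O(\eta^{1/2})$. There $p-\pi=-(1-s^2)(\tau-\tau_+)+b(\zeta)-b(\zeta_*)$, so again $\zeta$ is monotone and $\zeta_*-\zeta\asymp(\tau-\tau_+)^2$. The derivative $p_\zeta$ is $O(1)$ in the strip and $O(\eta)$ outside it. Hence $p-\pi$ differs from its barotropic value by $O(\eta^{1/2})$ in $C^1$. The profile therefore exists, converges at uniform exponential rates, and is within $O(\eta^c)$ of the barotropic one in $C^1$. Define $y_*$ by $\bar\zeta(y_*)=\zeta_*-\eta$. Then $y_*\asymp|\log\eta|$, and along the profile
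\begin{equation}\label{beta}
\beta=\hat\beta+O(\eta^{1/2}),\qquad \hat\beta=\frac{\bar\chi}{1+\bar\chi/2},\quad \bar\chi=\chi\Big(\frac{\bar\zeta-\zeta_*}\eta\Big).
\end{equation}
Here $d\hat\beta$ is a probability measure on $[y_*,\infty)$ with density $O(e^{-c(y-y_*)})$.

Let $\tau,v,p$ now denote perturbations, and let $z$ be $\gamma$ times the perturbation of $\zeta$. Let $\Phi_1=s\tau-v$ and $\Phi_2$ be the perturbations of the mass and momentum fluxes, and put $m=\mu/\bar\tau$. The eigenvalue equations for $Y=(\Phi_1,\Phi_2,v,z)$ are
\begin{equation}\label{ev}
\begin{gathered}
\Phi_1'=-\lambda\tau,\qquad\Phi_2'=-\lambda v,\qquad mv'=p+sv-\Phi_2+m\bar v'\tau/\bar\tau,\qquad p=-\mathsf c^2(\tau-\beta z),\\
sz'=-\lambda z+2m\bar v'v'-m(\bar v')^2\tau/\bar\tau-s\beta(\gamma\bar\zeta'p-\bar p'z).
\end{gathered}
\end{equation}
At either end, the spatial exponents are $-\lambda/s$ and the three roots $k$ of
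\[
(\lambda+sk)^2=k^2\big(\mathsf c^2+m(\lambda+sk)\big).
\]
For $\Re\lambda\ge0$, $\lambda\ne0$, no root is imaginary. Letting $\lambda\to+\infty$ shows that exactly one has positive real part. This root continues analytically through $\lambda=0$. Upstream it stays positive there, and downstream it is
\begin{equation}\label{k}
k(\lambda)=\frac\lambda{1-s}-\frac{m\lambda^2}{2(1-s)^3}+O(\lambda^3).
\end{equation}

Let $Y^-(y,\lambda)$ be the analytic solution asymptotic to the upstream unstable mode \cite{GZ}, scaled to be the derivative of the profile at $\lambda=0$. Let $l(\lambda)$ be the downstream left eigenvector for $k$ whose $\Phi_2$-component is $1$. The Evans function is
\[
D(\lambda)=\lim_{y\to+\infty}e^{-ky}\,l\cdot Y^- .
\]
On constant states $l(0)\cdot Y=(1-s)(p-v)$. Also $\partial_\lambda Y^-|_{\lambda=0}$ is, modulo $\bU'$, the $s$-derivative of the profile with fixed upstream state. So \eqref{hug} gives the relation of \cite{GZ,ZS} in the form
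\begin{equation}\label{ZS}
D(0)=0,\qquad D'(0)=\Delta(1+s-\Gamma).
\end{equation}

Let $D_0$ be the barotropic Evans function, so that $D_0'(0)=\Delta(1+s)$.

\begin{lemma}[cf.\ \cite{VY,HH}]\label{l:baro}
$D_0(\lambda)\ne0$ for $\Re\lambda\ge0$, $\lambda\ne0$.
\end{lemma}

\begin{proof}
A zero gives an exponentially decaying solution $(\tau,v)$ of mean zero. Put $P=\int_{-\infty}^y\tau$ and $H=\int_{-\infty}^yv-m\tau$. Then $\lambda P+sP'=H'+(mP')'$ and $\lambda H+sH'=\mathsf c^2P'$. Testing with $P$ and $\mathsf c^{-2}H$ gives
\[
\Re\lambda\int\big(|P|^2+\mathsf c^{-2}|H|^2\big)-\frac s2\int(\mathsf c^{-2})'|H|^2+\int m|P'|^2=0 .
\]
Since $(\mathsf c^{-2})'\le0$, the solution vanishes.
\end{proof}

\begin{lemma}\label{l:hf}
The zeros of $D$ in $\Re\lambda\ge0$ lie in a disc $|\lambda|\le R$ independent of $\eta$.
\end{lemma}

\begin{proof}
For small $\theta$, the function $g=e^{-\theta\langle y\rangle}+e^{-\theta\langle y-y_*\rangle}$ dominates the derivatives of $\bar p,\bar\tau,\bar v,\bar\zeta,\mathsf c,\beta$. With $\partial=\lambda+s\partial_y$ and $Z=(p,v,z)$, the equations have the form
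\begin{equation}\label{hf}
\mathsf c^{-2}\partial p+v'=\beta N+O(g|Z|),\qquad \partial v+p'=\big(mv'+O(g|Z|)\big)',\qquad \partial z=N+O(g|Z|),
\end{equation}
where $N=O(g)(|v'|+|Z|)$ is the perturbed heating rate. At a nonzero root of $D$, $p$ and $v$ decay and $z$ is bounded. Test \eqref{hf} with $\varpi Z$, where $\varpi=\exp(-M\int_{-\infty}^yg)$. The boundary term in $z$ has a good sign, and we obtain
\[
cM\int\varpi g|Z|^2+c\int\varpi|v'|^2\le C\int\varpi g|Z|^2+C_M\int\varpi g|v|^2 .
\]
For large $M$ this gives $\int g|Z|^2+\int|v'|^2\le C\int g|v|^2$. Testing the second equation with $gv$ now gives $|\lambda|\int g|v|^2\le C\int g|v|^2$.
\end{proof}

\subsection{The delayed feedback}
Compare \eqref{ev} with the following model. Take the barotropic coefficients, frozen at their limits for $y\ge y_*/2$, and add the single term $\hat\beta z$ to the equation for $mv'$. By \eqref{beta}, the two coefficient matrices differ by $O(\eta^c)$.

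Let $|\lambda|\le R$, with $\Re\lambda\ge0$ or $|\lambda|\le1/y_*$. On $y\le0$ and on $y\ge y_*$ the coefficients converge at uniform exponential rates, measured from $0$ and $y_*$. By the convergence lemma of \cite{PZ}, $Y^-(0)$ and $e^{ky_*}$ times the adjoint solution at $y_*$ differ by $O(\eta^c)$ from their model values. On $[0,y_*]$ the model's forward solution operator is $O(e^{\Re k(y-y')})$, so Gronwall's inequality gives a relative error $O(\eta^cy_*)$. After decreasing $c$, the two Evans functions differ by $O(\eta^c)$.

The model is triangular. For $y\ge y_*/2$ we have $z=\hat z(\lambda)e^{-\lambda y/s}$. Writing $\tilde k=k+\lambda/s$, we have $|\hat z|\le Ce^{\Re\tilde k\,y_*/2}$. For small $\lambda$, $\hat z=\hat z_0(\lambda)+O(\eta^c)$ with $\hat z_0$ analytic and independent of $\eta$. The argument for \eqref{ZS} and the first formula of \eqref{hug} give $\hat z_0=\lambda s\Delta^2+O(\lambda^2)$. The left eigenvector of the barotropic block is $(k/(\lambda+sk),\,1,\,-mk)$. Hence
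\begin{equation}\label{delay}
D=D_0-k\hat z\int\hat\beta e^{-\tilde ky}dy+O(\eta^c)=D_0-\frac{k\hat z}{\tilde k}\int e^{-\tilde ky}\,d\hat\beta(y)+O(\eta^c),
\end{equation}
the second form being the analytic continuation of the first.

Fix a small $r_0>0$. If $r_0\le|\lambda|\le R$ and $\Re\lambda\ge0$, then $\Re\tilde k\ge c$, so $D=D_0+o(1)\ne0$. For $|\lambda|\le r_0$ in the region considered, dividing by $D_0$ (and using the maximum principle near $0$) gives
\[
\frac D{D_0}=1-G+O(\eta^c),\qquad G=\mathsf a(\lambda)\int e^{-\tilde ky}d\hat\beta,\qquad \mathsf a=\frac{k\hat z_0}{\tilde kD_0},\qquad \mathsf a(0)=\frac j{1+s}.
\]

Suppose that $\Gamma\le1+s$, so $\mathsf a(0)\le1+O(\eta)$. Let $\Re\lambda\ge0$. As $\mathsf a$ is real on the real axis, $|\mathsf a(\lambda)|\le\mathsf a(0)(1+C\Re\lambda+C|\lambda|^2)$. By \eqref{k}, $\Re\tilde k\ge c(\Re\lambda+|\lambda|^2)$. Thus $|G|\le1-cy_*^{-3}$ when $y_*^{-2}\le|\lambda|\le r_0$, and $D\neq0$ there. On $|\lambda|\le2y_*^{-2}$ we have $-G'=\mathsf a(0)\tilde k'(0)y_*(1+o(1))$. With Cauchy's estimate for the error, we conclude that
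\begin{equation}\label{zeros}
D\ne0\ \text{ on }\{\Re\lambda\ge0,\ |\lambda|\ge y_*^{-2}\},\qquad \Re(D/D_0)'>0\ \text{ on }\{|\lambda|\le2y_*^{-2}\}.
\end{equation}

\subsection{Heat conduction}\label{s:kappa}

\begin{proof}[Proof of Theorem \ref{t:spec}]
Fix $\eta$. Since $c_v=\partial e/\partial T>0$, the curve defined by \eqref{prof} at $\kappa=0$ is normally repelling. By Fenichel's theorem \cite{Fe}, the profile persists for small $\kappa$ and nearby downstream states. It is a transversal connection from a repeller to a saddle, and as $\kappa\to0$ it converges with its derivatives, with uniform exponential decay.

The bound of Lemma \ref{l:hf} holds for eigenvalues, uniformly in small $\kappa$, with $R$ now depending on $\eta$. Indeed, the temperature perturbation is $T=\bar T(\beta p+\varkappa z)$, where $\varkappa>0$ by (E1), and $N$ acquires the term $\kappa(T'/\bar\tau+O(g|Z|))'$. Test with $\varpi(p,v,\varkappa z)$. The new term contributes a positive multiple of $\kappa\int\varpi|T'|^2$ on the left and at most $\kappa C_M\int\varpi g|Z|^2$ on the right, which is absorbed.

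For bounded $\lambda$, write the eigenvalue equations for the three fluxes, $v$ and $T$. The equation for $T$ is $\kappa T'=(s\bar\tau c_v+O(\kappa))T+{}$a linear form in the other four unknowns. Solving the associated Riccati equation backward from $+\infty$, as in the reduction lemma of \cite{MaZ1,PZ}, gives an invariant bundle on which $T$ is a linear function of those unknowns. This bundle is analytic in $\lambda$, converges exponentially at both ends, and contains all solutions bounded at $+\infty$. On it the system is a regular perturbation of \eqref{ev}. Its Evans function $D_\kappa$, defined as before, has the nonzero eigenvalues in $\Re\lambda\ge0$ as its nonzero roots there. It tends to $D$ locally uniformly as $\kappa,\delta_0\to0$. As in \eqref{ZS}, $D_\kappa(0)=0$ and $D_\kappa'(0)$ is a positive multiple of $1+s-\Gamma$.

By compactness, \eqref{zeros} holds for $D_\kappa$ for all shocks near the set where $\Gamma\le1+s$. So $D_\kappa/D_0$ is injective on the small disc, and real and increasing on its real diameter. Its only possible zero there is real and simple, and has the sign of $\Gamma-1-s$. This zero is present when $|\Gamma-1-s|$ is small.
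\end{proof}

\section{Reduction to the return map}\label{s:nl}

Let $(U_l,U_r)$ be trapping on $W$. The signed speeds $\sigma_1=-s_1$ and $\sigma_3=s_3$ are monotone in $w$, and we use either as the parameter. Normalize the profiles $\bU_i(y;w)$ by $\bar\tau_i(0;w)=\tau_i^\flat$, with $\tau_i^\flat$ independent of $w$.

An \emph{outer datum} consists of $w_1^0,w_3^0\in\operatorname{int}W$ and a smooth function $U^0$ on $\R$ with values in
\[
u_+\in\operatorname{int}W,\qquad u_-\in\operatorname{int}H_1(W),\qquad|u_0|<\delta .
\]
We require $U^0=U_1^+(w_1^0)$ near $(-\infty,\sigma_1(w_1^0)]$ and $U^0=U_3^+(w_3^0)$ near $[\sigma_3(w_3^0),\infty)$. It is convenient to call the initial time $t_0$ and to prescribe
\begin{equation}\label{data}
U(x,t_0)=U^0\Big(\frac x{t_0}\Big)+\sum_{i=1,3}\Big(\bU_i\big(x-\sigma_i(w_i^0)t_0;w_i^0\big)-U_i^+(w_i^0)\Big)+U^\sharp(x),
\end{equation}
where $\|\cosh(\theta x)U^\sharp\|_{H^{20}}<t_0^{-3}$. Since $\theta$ is smaller than the decay rates of the profiles, this open set contains data that are constant for large $|x|$.

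\begin{theorem}\label{t:map}
Fix $\mu,\eta,\kappa$ as in Theorem \ref{t:spec}. Let $\delta$ be small, and fix a trapping pair of size $\delta$ and an outer datum. For large $t_0$, the solution of \eqref{NS}, \eqref{data} is global and stays in a compact set, and $\|U_x(t)\|_{L^2}$ is bounded. There are curves $X_1<X_3$ with $X_i'=\sigma_i(w_i(t))$, $w_i(t)\in W$, for which the following holds, with constants independent of $t_0$.

{\rm(i)} $U=\bU_i(x-X_i;w_i)+O(t^{-1/24})$ on the upstream side of $X_i$.

{\rm(ii)} The function $\tU=U-\sum_i\big(\bU_i(x-X_i;w_i)-U_i^+(w_i)\big)$ lies in the window on $[X_1,X_3]$, and $\tU=U_i^+(w_i)+O(t^{-1/24})$ at $X_i$.

{\rm(iii)} Between the curves, $u_\pm(\tU)$ varies by $O(t^{-1/24})$ along segments $x\mp t={\rm const}$. So does $u_0(\tU)$ along segments $x={\rm const}$ in any fixed sector $|x|\ge c_0t$.
\end{theorem}

\subsection{The bootstrap}
Write \eqref{NS} as
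\[
U_t=N[U]=-A(U)U_x+B(U)U_{xx}+\big(0,\text{terms quadratic in }U_x\big),
\]
where $B=\operatorname{diag}(0,\mu/\tau,\kappa/(\tau c_v))$. In this section $p_\tau<0$ is taken at fixed $T$. The matrix $A^0=\operatorname{diag}(-p_\tau,1,c_v/T)$ symmetrizes $A$. A superscript $II$ denotes the $(v,T)$-components.

Define $X_i$ by $\tau(X_i,t)=\tau_i^\flat$, and then $w_i$ by $\sigma_i(w_i)=X_i'$. Put $V_i(y,t)=U(X_i+y,t)-\bU_i(y;w_i)$. For a large $\ell$, let
\begin{gather*}
n_1^2=\int_{y<1}|V_1|^2dy+\int_{y>0}\frac{|\partial_yV_1|^2}{(1+y)^2}dy,\qquad
Q_1^2=\frac1{t^2}+\int_{t_0}^t\frac{n_1(t')^2\,dt'}{(1+t-t')^2},\\
E_1=\int_{y<-\ell}e^{-\theta y}\,V_1\cdot A^0(U)V_1\,dy .
\end{gather*}
Define $n_3,Q_3,E_3$ symmetrically. On $I(t)=[X_1+\ell,X_3-\ell]$ put
\[
u=u(\tU),\qquad q=(q_-,q_0,q_+)=u_t,\qquad a=\tfrac34,\qquad \omega=(x^2+t)^{a/2}.
\]
We work on a time interval on which the following conditions hold.
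\begin{itemize}
\item[(B1)] $U$ lies in a fixed compact neighborhood of the profiles, $|U_x|\le C_0$, and $|\tau_x(X_i,t)|\ge1/C_0$.
\item[(B2)] $w_i\in W$, and $|u|_\infty\le3\delta<d$ on $I$.
\item[(B3)] $\displaystyle\mathcal M(t):=t^a\|q\|_{H^1(I)}^2+\int_I\omega|u_x|^2+\sum_i\Big(t^aE_i+\int_{t_0}^t t'^a n_i^2\,dt'\Big)\le t_0^{-1/16}$.
\end{itemize}
They hold strictly at $t_0$, where $\mathcal M=O(t_0^{-1/4})$. We shall improve each of them.

Below, $C$ and $c$ are independent of $\ell$ and $t_0$. The symbol $o(1)$ denotes a quantity that becomes arbitrarily small when first $\ell$, and then $t_0$, is taken large. Since $a<1$,
\begin{equation}\label{Qn}
t^aQ_i(t)^2+\int_{t_0}^tt'^aQ_i^2\,dt'\le Ct_0^{-1/4}+C\int_{t_0}^tt'^an_i^2\,dt' .
\end{equation}

Under (B1), the $x$-derivatives of $U$ up to order $15$ are uniformly bounded. Indeed, $v$ and $T$ solve uniformly parabolic scalar equations with Lipschitz coefficients in $x$ and bounded sources, so $v_x$ and $T_x$ are uniformly H\"older continuous. The function $\mathsf z=\mu(\log\tau)_x-v$ satisfies the damped equation
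\begin{equation}\label{eff}
\mathsf z_t=p_x=\mu^{-1}\tau p_\tau(\mathsf z+v)+p_TT_x .
\end{equation}
This gives the same bound for $\tau_x$, uniformly in time. Schauder estimates then gain one derivative of $(v,T)$, and the argument repeats. In particular the solution continues as long as (B1) holds. By (B3) and interpolation, the derivatives of $\tU$ of orders $1$ to $3$ are $o(1)$ on $I$. So are those of $U$ at distance more than $\ell$ upstream of $X_i$.

\subsection{The layers}
Here we drop the index $i=1$. Let $\|\cdot\|_k$ be the $H^k$ norm with weight $e^{-\theta\langle y\rangle}$.

\begin{lemma}\label{l:damp}
$\|V\|_8+|\sigma'|+|\sigma''|\le C\min\{Q,\ e^{C(t-t_0)}t_0^{-3}\}$.
\end{lemma}

\begin{proof}
With $\partial=\partial_t-\sigma\partial_y$,
\begin{equation}\label{Veq}
\partial V=N[\bU+V]-N[\bU]-\sigma'\partial_\sigma\bU .
\end{equation}
At $y=0$ we have $\sigma\tau_x+v_x=0$. Differentiating in time expresses $\sigma'$ as a smooth function of $\sigma$ and the $3$-jet of $V$ at $0$, vanishing with that jet. Likewise $\sigma''$ is such a function of the $5$-jet. So $|\sigma'|+|\sigma''|\le C\|V\|_6$.

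Put $\mathsf h=\mu(\log\tau-\log\bar\tau)_y-V^v=(\mu/\tau)V^\tau_y+O(V)$. By \eqref{eff} and \eqref{Veq},
\[
\partial\mathsf h=\mu^{-1}\tau p_\tau\mathsf h+O(V_y^{II},V,\sigma'),\qquad \partial V^{II}=B^{II}(U)V^{II}_{yy}+O(V_y,V,\sigma').
\]
Here $O(\cdot)$ denotes linear expressions whose coefficients have bounded derivatives. For small $\theta$, weighted energy estimates give
\begin{align*}
\tfrac d{dt}\|\partial_y^7\mathsf h\|_0^2&\le-c\|\partial_y^7\mathsf h\|_0^2+C\|V^{II}\|_8^2+C\|V\|_7^2,\\
\tfrac d{dt}\|\partial_y^8V^{II}\|_0^2&\le-c\|\partial_y^9V^{II}\|_0^2+C\|V\|_8^2,\qquad \tfrac d{dt}\|V\|_0^2\le C\|V\|_6^2 .
\end{align*}
Add the first, a small multiple of the second and a large multiple of the third, and interpolate. This gives $\mathsf E\asymp\|V\|_8^2$ with $\mathsf E'\le-c\mathsf E+C\|V\|_0^2$. Since $\|V\|_0\le Cn$ and $\mathsf E(t_0)\le Ct_0^{-6}$, both bounds follow.
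\end{proof}

Let $L$ be the linearization about a fixed profile in its rest frame. Then $L\bU'=0$ and $L\partial_\sigma\bU=-\bU'$.

\begin{lemma}\label{l:liou}
Let $\bU$ be stable. A continuous solution of $Z_t=LZ$ on $\R\times(-\infty,0]$ with $(1+|y|+|t|)^{-M}Z\in L^2$ for some $M$ is a polynomial in $t$.
\end{lemma}

\begin{proof}
The linearized stability theorem of Mascia and Zumbrun \cite{MaZ1,MaZ2}, which applies to \eqref{NS} whenever $p_\tau<0<c_v$, gives $\|e^{tL}f\|_{L^2}\le C\|f\|_{L^1\cap L^2}$ for a stable Lax profile. The basic energy estimate shows that $e^{tL}$ has norm at most $Ce^{Ct}$ on $L^2(e^{-|y-y_0|}dy)$, uniformly in $y_0$. To estimate $e^{tL}f$ near $y_0$, split $f$ at $|y-y_0|=C'(1+t)$ and apply the first bound inside and the second outside. We find that $e^{tL}$ maps $L^2(\langle y\rangle^{-2M}dy)$ to $\mathcal H=L^2(\langle y\rangle^{-2M-2}dy)$, with norm polynomial in $t$. Continuing $Z$ forward from almost any time therefore gives an $\mathcal H$-valued tempered solution for $t\in\R$.

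Let $\lambda\ne0$ be imaginary. By the dissipativity of the endstates \cite{Ka}, the eigenvalue equations have exponential dichotomies on both half-lines, with equal indices. Since $\lambda$ is not an eigenvalue, they have a dichotomy on $\R$. Thus $\lambda-L$ is invertible on $\mathcal H$, with inverse smooth in $\lambda$. So the Fourier transform of $Z$ in $t$ is supported at the origin.
\end{proof}

The equation $LV^*=\partial_\sigma\bU$ has a unique solution of polynomial growth with $V^*\in L^2(-\infty,0)$ and $V^{*\tau}(0)=0$. To see this, integrate its conservative form from $-\infty$. The result is the linearization of \eqref{prof}, with a source that decays at $-\infty$ and is asymptotically affine at $+\infty$. All solutions decay at the repeller. At the saddle, those of polynomial growth form a line with direction $\bU'$, and the phase condition selects one. Moreover $V^*$ decays exponentially at $-\infty$, and
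\begin{equation}\label{Vstar}
V_y^*=-(A(U^+)-\sigma)^{-1}\partial_\sigma U^++O(e^{-cy})\quad\text{as }y\to+\infty,
\end{equation}
with corresponding bounds on derivatives.

\begin{lemma}\label{l:rigid}
For all $\ell$ and $\eps>0$, if $t_0$ is large then $|\sigma''|+\|V-\sigma'V^*\|_{C^6[-\ell,\ell]}\le\eps Q$.
\end{lemma}

\begin{proof}
Otherwise there are solutions with $t_0\to\infty$, and times $t_1$, at which the inequality fails. By the second bound of Lemma \ref{l:damp}, $t_1-t_0\to\infty$. For $t\le0$ consider $V(y,t_1+t)/Q(t_1)$ and $\sigma'(t_1+t)/Q(t_1)$. The definition of $Q$ gives $Q(t_1+t)\le(1+|t|)Q(t_1)$, and $Q(t_1)\to0$ by \eqref{Qn} and (B3).

By Lemma \ref{l:damp} and \eqref{Veq}, a subsequence converges locally uniformly, with six $y$-derivatives, to a pair $(\hat V,\varsigma)$. The normalized $\sigma''$ converges to $\varsigma'$, and $\sigma$ converges to a constant. The limit satisfies
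\[
\hat V_t=L\hat V-\varsigma(t)\partial_\sigma\bU,\qquad \hat V^\tau(0,t)=0,\qquad |\varsigma|\le C(1+|t|),\qquad\int_{-\infty}^0\frac{\hat n(t)^2\,dt}{(1+|t|)^2}\le1,
\]
where $\hat n$ is the norm $n$ of $\hat V$. Let $\Xi''=\varsigma$. Then $Z=\hat V+\Xi'\partial_\sigma\bU-\Xi\,\bU'$ solves $Z_t=LZ$. By Theorem \ref{t:spec} and Lemma \ref{l:liou}, $Z$ is a polynomial in $t$. Since $Z^\tau(0,t)=-\Xi\,\bar\tau'(0)$, so are $\Xi$ and $\hat V$. The integral bound forces $\hat V$ to be independent of $t$. Hence $\varsigma$ is constant and $\hat V=\varsigma V^*$, a contradiction.
\end{proof}

Apply the lemma with $\eps=e^{-\ell}$. By \eqref{Veq}, $V_t=O(\eps Q)$ on $[-\ell,\ell]$. Together with \eqref{Vstar}, this gives at $x=X_1+\ell$, up to errors $O(e^{-c\ell}Q)$,
\[
u_t+\sigma u_x=\frac d{dt}u(U^+),\qquad u_t+\Sigma u_x=0,\qquad u_{xx}=q_x=q_t=q_{xx}=0 .
\]
So at the two ends of $I$, with the same errors,
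\begin{equation}\label{bc}
q_0=0,\qquad q_+=\frac{w_i'}{1-\sigma_i},\qquad q_-=\frac{H_i'(w_i)\,w_i'}{1+\sigma_i},\qquad u_x=O(\sigma_i').
\end{equation}

\subsection{The energy estimate}
Write $Q^2=Q_1^2+Q_3^2$ and $|\sigma'|^2=\sigma_1'^2+\sigma_3'^2$. Let $y_1=x-X_1$ and $y_3=X_3-x$. Integrals in $x$ are over $I$.

\begin{proposition}\label{p:energy}
If $\delta$ is small in terms of $\mu,\kappa$ and the gas, and $\ell$ and then $t_0$ are large, then $\mathcal M(t)\le Ct_0^{-1/8}$.
\end{proposition}

\begin{proof}
\emph{Step 1: the outer equations.} Let $R=\tU_t-N[\tU]$. In the left half of $I$, \eqref{Veq} gives
\[
R=N[\bU_1+V_1]-N[\bU_1]-N[U_1^++V_1]-\sigma_1'\partial_\sigma(\bU_1-U_1^+)+O(e^{-ct}).
\]
The main part vanishes if $V_1=0=\sigma_1'$, and also if $\bU_1\equiv U_1^+$. So Lemma \ref{l:damp} yields
\begin{equation}\label{res}
\ff:=|R|+|R_x|+|R_t|+|R_{xt}|\le C(e^{-cy_1}+e^{-cy_3})Q .
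\end{equation}
By \eqref{linear},
\begin{equation}\label{outer}
u_t+\Sigma u_x=(\mathsf B(u)u_x)_x+\mathsf Q(u)(u_x,u_x)+(\partial u/\partial U)R,
\end{equation}
with $\mathsf Q$ bilinear. The diagonal entries of $\mathsf B$ are positive: they are $(\mu+\kappa\beta^2T)/(2\tau)$, twice, and $\kappa T_\zeta/(\tau\gamma)$. It is essential here that $\Sigma$ is constant.

Define
\begin{gather*}
\mathsf y=y_1^{-3/2}+y_3^{-3/2},\qquad g=\omega^{-2}+\mathsf y,\qquad G=\int_0^x\omega^{-2}dx'-2y_1^{-1/2}+2y_3^{-1/2},\\
\fr=(|u_x|+|q|+g+t^{-1})(|q|+|q_x|)+\ff .
\end{gather*}
Then $G=o(1)$, $G_x=g$ and $G_t=s_1y_1^{-3/2}-s_3y_3^{-3/2}+O(t^{-5/4})$. Both $|(\omega^{-1})_x|$ and $(t\omega)^{-1}$ are $O(\omega^{-2})$, so $\sup|q|^2/\omega\le C\int(|q_x|^2+g|q|^2)$. Since $\int\omega(|u_x|^2+|q|^2)=o(1)$ by (B3), it follows that
\begin{equation}\label{rem}
\int(\fr^2+\ff|q|)\le o(1)\Big(\int(|q_x|^2+g|q|^2)+Q^2\Big)+Ct^{-2}\int|q|^2 .
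\end{equation}

\emph{Step 2: time derivatives.} We use characteristic weights in the spirit of \cite{Go,Al}, and a compensator as in \cite{Ka}. With $m_1=\min H_1'$, let $\mathsf A=\operatorname{diag}(\mathsf A_-,t^a,\mathsf A_+)$, where
\[
\mathsf A_-=(t+x)^ae^{G},\qquad \mathsf A_+=\tfrac12m_1^2(t-x)^ae^{-G}.
\]
These weights are comparable to $t^a$, and $(\partial_t\pm\partial_x)\mathsf A_\pm\le t^a(-cg+Ct^{-5/4})$. Since $\Sigma$ has distinct entries, there is a skew matrix $\mathsf K(u,x,t)=O(t^a)$ such that the symmetric part of $\mathsf{AB}+\Sigma\mathsf K$ is diagonal, hence at least $ct^a$. Its first derivatives are $t^aO(|u_x|+|q|+g+t^{-1})$.

Let $Y=\tU_{xt}$. The equations give $\tU^{II}_{xx}=O(|q|+|u_x|+\ff)$. Differentiating in $t$ therefore yields
\begin{gather*}
q_t+\Sigma q_x=(\mathsf Bq_x+O(\fr))_x+O(|u_x|(|q_x|+\fr)+\ff),\qquad q_t+\Sigma q_x=O(|Y_x^{II}|+\fr),\\
Y_t+(AY)_x-(BY_x)_x=\big(0,O(\fr)\big)_x+\big(O(\ff),0\big).
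\end{gather*}
The last line is split into $\tau$- and $II$-components, and uses the linearity of the first equation of \eqref{NS}. Integrate by parts. Up to boundary terms and errors $Ct^a\int\big(\fr(|q_x|+|Y_x^{II}|+\fr)+\ff|q|\big)$, we obtain
\begin{align*}
\tfrac d{dt}\textstyle\int q\cdot\mathsf Aq&=\textstyle\int q\cdot(\mathsf A_t+\Sigma\mathsf A_x)q-2\int q_x\cdot\mathsf{AB}q_x,\\
\tfrac d{dt}\textstyle\int q\cdot\mathsf Kq_x&\le\textstyle-2\int q_x\cdot\Sigma\mathsf Kq_x+Ct^a\int|q_x||Y_x^{II}|,\\
\tfrac d{dt}\,t^a\textstyle\int Y\cdot A^0Y&\le\textstyle-ct^a\int|Y_x^{II}|^2 .
\end{align*}
Let $\cE_q$ be the sum of the first two integrals on the left and a large multiple of the third.

By \eqref{bc} and the line before it, all boundary terms are $o(1)t^aQ^2$, except for
\[
w_1'^2\Big(\frac{\mathsf A_+}{1+s_1}-\frac{\mathsf A_-H_1'^2}{1-s_1}\Big)
+w_3'^2\Big(\frac{\mathsf A_-H_3'^2}{1+s_3}-\frac{\mathsf A_+}{1-s_3}\Big).
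\]
The bounds on $s_i$ in (T1) also hold for $|X_i|/t$. So by (T2), the two brackets divided by $m_1^2t^a$ are at most, up to $o(1)$,
\[
\frac{1.6^{3/4}}{2\cdot1.4}-\frac{0.4^{3/4}}{0.6}<-0.3\qquad\text{and}\qquad
\frac{25\cdot2^{3/4}}{1.9}-\frac{(j_3^*/2)^{3/4}}{4j_3^*}<-20 .
\]
This is the Doppler gain. Since $|w_i'|\asymp|\sigma_i'|$, we conclude that
\begin{multline}\label{Eq}
\cE_q'+ct^a\Big(|\sigma'|^2+\int\big(g(q_-^2+q_+^2)+|q_x|^2\big)\Big)\\
\le Ct^a\int\big(\fr^2+\ff|q|+t^{-1}q_0^2+t^{-5/4}|q|^2\big)+o(1)t^aQ^2 .
\end{multline}

\emph{Step 3: the entropy gradient.} This is not controlled by time derivatives. Write $u_0=\hat u_0(p,T)$, and replace the pressure by the total stress: for the state $\tU$, set
\[
\xi=\hat u_0(\pi,T),\qquad\pi=p-\mu v_x/\tau .
\]
Then $|\xi|\le4\delta$. Up to $O(\ff)$ we have $v_x=\tau_t$, $\pi_x=-v_t$, $\pi_{xx}=-v_{xt}$ and $(v_x/\tau)_x=(\log\tau)_{xt}$. Hence
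\begin{equation}\label{ux}
|u_x|\le C(|\xi_x|+|q|+|q_x|+\ff).
\end{equation}
Modulo $O(|q_x|+|q|^2+\xi_x^2+\ff)$, the same identities give $\xi_t=q_0$ and $\xi_{xx}=(\partial_T\hat u_0)T_{xx}$, while the energy equation gives $\gamma q_0=\kappa T_{xx}/\tau$. Thus
\begin{equation}\label{heat}
\xi_t\ \text{and}\ q_0\ \text{both equal}\ \ \mathsf d\,\xi_{xx}+O(\xi_x^2+|q_x|+\fr),\qquad c\le\mathsf d\le C,
\end{equation}
with constants that depend only on $\mu,\kappa$ and the gas.

Let $\cE_\xi=\int\Omega\xi_x^2$, where $\Omega=\omega\exp(2y_1^{-1/2}+2y_3^{-1/2})$, and put $\omega_1=\omega/(x^2+t)$. Then $\Omega_t\le-c\omega\mathsf y+C\omega_1$ and $\Omega_x^2/\Omega\le C(\omega_1+\omega\mathsf y^2)$. So \eqref{heat} and \eqref{bc} give
\[
\cE_\xi'+c\int\omega(\xi_{xx}^2+\mathsf y\xi_x^2)\le C\int\big(\omega\xi_x^4+\omega_1\xi_x^2+t^a(|q_x|^2+\fr^2)\big)+Ct^a|\sigma'|^2+o(1)t^aQ^2 .
\]
In the first two terms on the right, integrate one factor $\xi_x$ by parts. Using $\int\omega_1^2/\omega\le Ct^{-9/8}$, we find for any $\eps>0$ that
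\[
\int\omega\xi_x^4\le C\delta^2\int(\omega\xi_{xx}^2+\omega_1\xi_x^2)+o(1)t^aQ^2,\qquad
\int\omega_1\xi_x^2\le\eps\int\omega\xi_{xx}^2+C_\eps t^{-9/8}.
\]
For $\delta$ small in terms of the constants in \eqref{heat}, this yields
\begin{equation}\label{Exi}
\cE_\xi'+c\int\omega(\xi_{xx}^2+\xi_x^4+\mathsf y\xi_x^2)\le Ct^a\Big(|\sigma'|^2+\int(|q_x|^2+\fr^2)\Big)+Ct^{-9/8}+o(1)t^aQ^2 .
\end{equation}

\emph{Step 4: upstream.} Ahead of the $1$-shock all characteristics are incoming, so $A^0(A-\sigma_1)$ is positive definite. Test \eqref{Veq} with $e^{-\theta y}A^0V_1$ on $y<-\ell$. Transport contributes $-c\theta E_1$, while the commutator of the weight with the diffusion contributes only $C\theta^2E_1$. Terms containing derivatives of $U$ or $\bU_1$ have coefficients $o(1)$; those with $V^\tau_y$ in the $II$-equations are first integrated by parts. The source $\sigma_1'\partial_\sigma\bU_1$ and, by Lemma \ref{l:rigid}, the boundary terms contribute $O(e^{-c\ell}Q^2)$. For small $\theta$, therefore,
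\begin{equation}\label{Eup}
(t^aE_i)'+ct^aE_i\le o(1)t^aQ^2 .
\end{equation}

\emph{Step 5: conclusion.} Let $\cE=\cE_q+\eps_1\cE_\xi+t^a(E_1+E_3)$, with $\eps_1$ small and independent of $\ell$, and let
\[
\cD=t^a\Big(|\sigma'|^2+E_1+E_3+\int(g|q|^2+|q_x|^2)\Big)+\int\omega(\xi_{xx}^2+\xi_x^4+\mathsf y\xi_x^2).
\]
By \eqref{ux}, $\cE+o(1)t^aQ^2$ controls the terms of $\mathcal M$ other than the time integrals. We have $t^a(g+t^{-1})\le o(1)\omega$, so \eqref{heat} bounds $t^a\int(g+t^{-1})q_0^2$ by $o(1)(\cD+t^a\int\fr^2)$. Combining \eqref{rem}, \eqref{Eq}, \eqref{Exi}, \eqref{Eup} and (B3), we obtain
\begin{equation}\label{total}
\cE'+c\cD\le o(1)t^aQ^2+Ct^{-9/8}.
\end{equation}

We claim that $t^an_i^2\le C\cD+o(1)t^aQ^2+Ct^{a-2}$. On $|y|\le\ell$ this is Lemma \ref{l:rigid}, because $V^*$ has finite norm $n$. Farther upstream use $E_i$. In $I$, for $y_i\le ct$, use \eqref{ux} and $\omega\asymp t^a$. On the rest of the line the weight in $n_i^2$ is $O(t^{-2})$, and $\|U_x\|_{L^2(\R)}\le C$ by (B3) and interpolation.

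Now integrate \eqref{total}, using $\cE(t_0)\le Ct_0^{-1/4}$, and absorb the terms in $Q$ by \eqref{Qn}.
\end{proof}

\subsection{Proof of Theorem \ref{t:map}}
Fix $\ell$. Proposition \ref{p:energy} improves (B3). The identities used for \eqref{ux} show that $p_x$ and $v_x$ are $O(|q|+|q_x|+\ff)$. Hence
\begin{equation}\label{rates}
\|\partial_xu_\pm\|_{L^2(I)}+Q\le Ct^{-3/8},\qquad\|u_x\|_{L^2(I)}\le Ct^{-3/16},\qquad\int t^a|\sigma'|^2dt\le C .
\end{equation}
Assertion (i) and the boundary values in (ii) follow from Lemma \ref{l:damp}, the bound on $E_i$, and interpolation.

A segment as in (iii) that starts at time $t$ ends by time $Ct$. Average the relevant component of \eqref{outer} against a smooth kernel of width $\mathsf w=t^{2/3}$ moving with the segment. Put the derivative in the diffusion term on the kernel. While the segment is farther than $2\mathsf w$ from the shocks, $R$ is negligible, and the average changes in total by at most
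\[
Ct\big(\mathsf w^{-3/2}t^{-3/16}+\mathsf w^{-1}t^{-3/8}\big)\le Ct^{-1/24}.
\]
By \eqref{rates}, the average differs from the point value by $O(\mathsf w^{1/2}t^{-3/8})=O(t^{-1/24})$. For $u_0$ we use here that $\omega\asymp t^a$ in the sector. The segment is within $2\mathsf w$ of a shock only for a time $O(\mathsf w)$. During that time, again by \eqref{rates}, $\tU-U_i^+(w_i)$ and the change in $w_i$ are $O(t^{-1/24})$. This proves (iii).

It follows that $w_3$ is always within $O(t_0^{-1/24})$ of an earlier value of $w_1$ or an initial value of $u_+$. Similarly, $H_1(w_1)$ is that close to $H_3(W)$ or to an initial value of $u_-$. By (T3), first $w_1$ and then $w_3$ stay in a fixed compact subset of $\operatorname{int}W$, and $|u_\pm|<2\delta$.

To bound $u_0$ near $x=0$, let $\varphi=(\pm u_0-2\delta)_+$. By (B3), $\varphi$ vanishes within $t^{1/2}$ of the shocks, so $R$ is negligible on its support. Test the equation $\gamma\zeta_t=\mu v_x^2/\tau+(\kappa T_x/\tau)_x+O(R)$ with $\pm\varphi/\gamma$, and use $T_x=T_\zeta\zeta_x+T_pp_x$ with $T_\zeta>0$. For small $\delta$,
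\[
\frac d{dt}\int\varphi^2\le-(c-C\delta)\int\varphi_x^2+C\int(p_x^2+v_x^2)+Ct^{-2}\le Ct^{-3/4}.
\]
Thus $\sup\varphi^2\le2\|\varphi\|_{L^2}\|u_x\|_{L^2}\le Ct^{1/8-3/16}$, and (B2) is improved. So is (B1), since $U$ is within $o(1)$ in $C^1$ of a profile near each shock and upstream, and equals a slowly varying $\tU$ plus small tails in between. The theorem follows by continuation. \qed

\section{Proofs of the main theorems}\label{s:end}

Choose $\eta$, then $\kappa$, then $\delta$ small enough for the preceding results, and apply Theorem \ref{t:map}. Translating the initial time from $t_0$ to $0$ does not affect the conclusions.

Label the right-moving rays by $\alpha=t-x\ge\alpha_0:=t_0-X_1(t_0)$. Let $\psi(\alpha)$ be the value of $w_1$ when the ray leaves $X_1$. The ray is reflected at $X_3$ along $t+x={\rm const}$, and then leaves $X_1$ again with a label $\cT\alpha$. The map $\cT$ is increasing, $2\alpha\le\cT\alpha\le C\alpha$, and $\cT'=\rho(s_3)\rho(s_1)$ with the speeds taken at the two reflections. Theorem \ref{t:map} gives
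\begin{align}
\psi(\cT\alpha)&=F(\psi(\alpha))+O(\alpha^{-1/24}),\label{rec}\\
\log\cT'(\alpha)&=\log\rho\big(s_3(\psi(\alpha))\big)+\log\rho\big(s_1(\psi(\cT\alpha))\big)+O(\alpha^{-1/24}).\label{stretch}
\end{align}
Along an orbit of $\cT$ the errors decay geometrically, and they are uniformly small when $t_0$ is large.

\subsection{Proof of Theorem A}
Take a pair from Proposition \ref{p:two}. That proposition and Theorem \ref{t:spec} give (i). Take any outer datum with $u_+\not\equiv w_0$, and put $\Lambda=\exp(\Theta(w_a)+\Theta(w_b))$.

By \eqref{doppler} there is a small closed neighborhood $\mathcal N$ of $w_0$ on which $2\Theta<\log\Lambda$. Let $\mathcal O$ be the open set of $\alpha$ for which the sequence $\psi(\cT^n\alpha)$ does not remain in $\mathcal N$. If $\mathcal N$ is small and $t_0$ is large, then $\mathcal O$ meets $[\alpha_0,\cT\alpha_0]$, by the choice of the datum. A sequence that has left $\mathcal N$ comes near the $2$-cycle in a bounded number of steps, by \eqref{rec}, and then converges to it geometrically. So $\psi\circ\cT^{2n}$ converges locally uniformly on $\mathcal O$ to $w_a$ or $w_b$. Both limits occur, since $\cT$ exchanges them.

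Let $\Psi_n=\Lambda^{-n}\cT^{2n}$. Summing \eqref{stretch} along orbits shows that $\Psi_n'$ is uniformly bounded and converges pointwise. The limit is positive on $\mathcal O$ and zero off $\mathcal O$. Moreover
\[
\Psi_n(\alpha_0)=\Lambda^{-n}\alpha_0+\sum_{m<n}\Lambda^{m-n}\int_{\alpha_0}^{\cT^2\alpha_0}\Psi_m'
\]
has a positive limit. So $\Psi_n$ converges locally uniformly to a nondecreasing Lipschitz function $\Psi$, with $\Psi\circ\cT^2=\Lambda\Psi$. Almost every $\alpha'\ge\Psi(\alpha_0)$ equals $\Psi(\alpha)$ for some $\alpha\in\mathcal O$, and then $\Psi_n^{-1}(\alpha')\to\alpha$. Hence
\[
\psi(\Lambda^n\alpha')\to\psi_\infty(\alpha')\in\{w_a,w_b\}\qquad\text{for almost every }\alpha'>0,
\]
and each value is taken on a set of positive measure.

Along $X_i$ we have $dt/d\alpha=1/(1-\sigma_i)$, and $w_i=\psi(\alpha)+o(1)$. The rescaled shock curves, and the rescaled reflection times as functions of $\alpha$, therefore converge locally uniformly. The latter functions are uniformly bi-Lipschitz. By Theorem \ref{t:map}, $U(\Lambda^nx,\Lambda^nt)$ converges locally in measure, hence in $L^1_{\rm loc}$, to a $\Lambda$-invariant function $U_\infty$.

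Since $\|U_x\|_{L^2}$ is bounded, the rescaled viscous fluxes tend to zero in $L^2_{\rm loc}$, both in \eqref{NS} and in the inequality $S_t\ge(\kappa T_x/(\tau T))_x$. So $U_\infty$ is an entropy solution. It equals $U_l$ for $x<-t$ and $U_r$ for $x>t$, so it has the Riemann data. Its left shock travels at each of the distinct speeds $\sigma_1(w_a)$ and $\sigma_1(w_b)$ for a set of times of positive measure, so it is not self-similar. This proves (ii).

Finally, write $1/\nu=\Lambda^n\lambda$ with $1\le\lambda<\Lambda$. Along any sequence $\nu\to0$ on which $\lambda\to\lambda_\infty$, we have $U^\nu\to U_\infty(\lambda_\infty x,\lambda_\infty t)$. These dilates are not all equal, and none is self-similar. This proves (iii). \qed

\subsection{Proof of Theorem B}
Take a pair from Proposition \ref{p:horse}, and measure $\psi$ in the coordinate $z$. Call an interval of labels a \emph{crossing} if $\psi>1.3$ at one endpoint and $\psi<-1.3$ at the other. Choose the outer datum so that $H_1^{-1}(u_-)$ takes both values $z=\pm1.5$. For large $t_0$ there is then a crossing $J\subset[\alpha_0,\cT\alpha_0]$.

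By continuity, every crossing contains two disjoint subintervals that $\psi$ maps onto $[0.1,1.3]$ and $[-1.3,-0.1]$, with endpoints going to endpoints. By \eqref{rec} and Proposition \ref{p:horse}, $\cT^2$ maps each of them onto a crossing. Hence $\cT^{2n}J$ contains $2^n$ disjoint crossings. Taking nested intervals, every sequence of signs is realized by some $\alpha\in J$, in the sense that $\epsilon_n\psi(\cT^{2n}\alpha)\in[0.1,1.3]$ for all $n$. Since $\sigma_1$ is monotone in $w$, this is the assertion about the shock speed.

Now fix a large $t$ and put $\alpha_1=t-X_3(t)$. The labels in $[\alpha_1,\cT\alpha_1]$ are those of the right-moving rays present at time $t$, followed by those of the next reflections of the left-moving rays present at time $t$. On this interval, up to $o(1)$, $\psi$ is therefore a monotone reparametrization of $u_+(\cdot,t)$ followed by one of $H_1^{-1}(u_-(\cdot,t))$.

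Let $n$ be the least integer with $\cT^{2n}\alpha_0\ge\alpha_1$. Then $n\ge c\log t$ and $\cT^{2n}J\subset[\alpha_1,\cT^3\alpha_1]$. For some $m\in\{0,1,2\}$, the interval $[\cT^m\alpha_1,\cT^{m+1}\alpha_1]$ contains at least $(2^n-2)/3$ disjoint crossings. By \eqref{rec} and the Lipschitz continuity of $F$, $\psi$ changes by at least a fixed amount across each of their preimages under $\cT^m$. So $\tU(\cdot,t)$ has variation at least $c2^n\ge ct^\vartheta$. The variation of $U-\tU$ is bounded, and the theorem follows. \qed

\end{document}
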